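\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title[Central zeros of modular $L$-functions]{Central zeros of modular $L$-functions:\\ a mollifier longer than the level and the limit of the method}
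\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Order the holomorphic newforms of fixed weight $k\ge4$ and squarefree level by their level. Under the generalised Riemann Hypothesis we prove that $L(\frac12,f)\ne0$ for at least $3/4$ of the even forms, and that $L'(\frac12,f)\neq0$ for at least $63/64$ of the odd forms, with logarithmic lower bounds for these values. The best earlier proportions under the same hypothesis were $69.8\%$ and $97.8\%$, obtained by Chandee, Li and Milinovich (2026) from one-level densities. We use a mollifier of length $q^{3/2-\eps}$, where $q$ is the level. Its second moment is evaluated on average over $q$ by passing to the complementary level, and the root number never has to be averaged. We also show that at least $7/8$ of all the forms have analytic rank at most one. Finally, we construct discrete matrix ensembles which have the moments used in these arguments and for which each of the three constants is attained.
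\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix an even integer $k\ge4$. Let $H(q)$ be the set of normalised newforms of weight $k$ for $\Gamma_0(q)$, and let $H^+(q)$ and $H^-(q)$ consist of the \emph{even} and the \emph{odd} ones, those with root number $+1$ and $-1$. Write $\cF(Q)$ and $\cF^\pm(Q)$ for the unions of these sets over the squarefree levels $1<q\le Q$. The analytic rank $\rk(f)$ is the order of vanishing of $L(s,f)$ at the centre $s=\frac12$. Its parity is fixed by the root number, and one expects that $\rk(f)\le1$ for almost all $f$. We ask for what proportion this can be proved under the generalised Riemann Hypothesis (GRH).

\subsection{Two routes to non-vanishing}

\emph{Mollified moments.} One multiplies $L(\frac12,f)$ or $L'(\frac12,f)$ by a Dirichlet polynomial of length $q^{\theta/2}$ that imitates $1/L(\frac12,f)$, and compares the first and second moments of the product. At a single level these moments are known for $\theta<1$. In this way Iwaniec and Sarnak~\cite{IS00} showed that $\rk(f)=0$ for at least half of the even forms. For weight two and prime level, Kowalski and Michel~\cite{KM00} showed that $\rk(f)=1$ for at least $7/8$ of the odd forms; see also Kowalski, Michel and VanderKam~\cite{KMV00}. These results are unconditional.

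\emph{Low-lying zeros.} Under GRH the rank is at most the sum of a nonnegative test function over the zeros, and the explicit formula converts this into a sum over primes $p\le q^\sigma$. Iwaniec, Luo and Sarnak~\cite{ILS00} handled $\sigma<2$ and obtained the proportions $9/16$ and $15/16$. Baluyot, Chandee and Li~\cite{BCL23} found that an average over the level allows $\sigma<4$, when the two signs are taken together. Chandee, Li and Milinovich~\cite{CLM26} separated the signs in the range $\sigma<3$. With the optimal test functions they obtained the proportions $0.69818\ldots$ for even forms and $0.97847\ldots$ for odd forms, the best known until now.

\subsection{Results}
By GRH we mean the Riemann Hypothesis for Dirichlet $L$-functions, for the $L$-functions of holomorphic and Maass newforms with trivial character, and for the symmetric squares of the holomorphic ones.

\begin{mainthm}\label{thm:main}
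Assume GRH. Then, with $q$ denoting the level of $f$,
\begin{align*}
 \liminf_{Q\to\infty}\frac{\#\{f\in\cF^+(Q):|L(\frac12,f)|\ge(\log q)^{-2}\}}{\#\cF^+(Q)}&\ \ge\ \frac34,\\
 \liminf_{Q\to\infty}\frac{\#\{f\in\cF^-(Q):|L'(\frac12,f)|\ge(\log q)^{-1}\}}{\#\cF^-(Q)}&\ \ge\ \frac{63}{64}.
\end{align*}
\end{mainthm}

\begin{mainthm}\label{thm:joint}
Assume GRH. Then
\[
 \liminf_{Q\to\infty}\frac{\#\{f\in\cF(Q):\rk(f)\le1\}}{\#\cF(Q)}\ \ge\ \frac78 .
\]
\end{mainthm}

The average of the two constants in Theorem~\ref{thm:main} is $111/128$, so Theorem~\ref{thm:joint} needs its own argument. That argument is short. It combines the parity of the rank with the density theorem for $\sigma<4$, and it shows that the non-vanishing proportion $3/4$ was already within reach of~\cite{BCL23,CLM26}. It gives neither $63/64$ nor any lower bound for the size of the $L$-values.

\begin{center}
\begin{tabular}{@{}llll@{}}
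\toprule
Under GRH & Input & Even forms & Odd forms\\
\midrule
\cite{ILS00} & one-level density, $\sigma<2$ & $0.5625$ & $0.9375$\\
\cite{CLM26} & one-level density, $\sigma<3$ & $0.69818\ldots$ & $0.97847\ldots$\\
Theorem~\ref{thm:main} & mollifier, $\theta<3$ & $0.75$ & $0.984375$\\
\bottomrule
\end{tabular}
\end{center}

One may ask whether a better mollifier, or higher-level densities in the same ranges, would give more. In the random matrix model we can answer this. A form of level $q$ is modelled by a matrix $U\in O(2n)$, and its root number by $\det U$. Let $e^{\pm i\phi_j}$ be the eigenvalues of $U$, leaving out the forced eigenvalues $\pm1$ when $\det U=-1$. Give $\tr U^m$ the \emph{weight} $m$. A Dirichlet polynomial of length $q^\sigma$ then corresponds to a polynomial in the traces of weight $2n\sigma$, which has degree at most $2n\sigma$ in each $\cos\phi_j$. An $L$-value corresponds to a value of the characteristic polynomial, which has degree one in each $\cos\phi_j$.

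Call a probability measure on the spectra of matrices of determinant $\pm1$ a \emph{mimic} if it agrees with Haar measure on that component of $O(2n)$ for all symmetric polynomials of degree at most $6n$ in each $\cos\phi_j$.

\begin{mainprop}\label{prop:ceiling}
Let $n\ge2$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item There are mimics $\mathbb P^+$ and $\mathbb P^-$, for the two determinants, such that $\frac12(\mathbb P^++\mathbb P^-)$ agrees with Haar measure on $O(2n)$ for all polynomials in the traces of weight less than $8n$, and such that $1$ is an eigenvalue with $\mathbb P^+$-probability $\frac14-\frac1{8n}$.
\item There is a mimic for determinant $-1$ under which $1$ is a triple eigenvalue with probability $\frac1{64}+O(\frac1n)$.
\end{enumerate}
\end{mainprop}

Thus $3/4$ and $7/8$ are the limit of what follows in the model from all statistics with $\sigma<3$ for each sign and $\sigma<4$ for both signs together. Likewise $63/64$ is the limit for the statistics of the odd forms with $\sigma<3$.

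\subsection{The idea}\label{sec:idea}
Put
\[
 \xi_f(s)=\Bigl(\frac{\sqrt q}{2\pi}\Bigr)^{s}\,\frac{\Gamma(\frac k2+s)}{\Gamma(\frac k2)}\,L(\tfrac12+s,f),\qquad\text{so that}\qquad \xi_f(s)=\pm\xi_f(-s)\quad(f\in H^\pm(q)).
\]
The number $\xi_f(0)$ equals $L(\frac12,f)$ for even $f$ and $0$ for odd $f$. The number $\xi_f'(0)$ equals $L'(\frac12,f)$ for odd $f$ and $0$ for even $f$. Each of them therefore selects one sign, and we may average over the whole family. The root number also drops out of the approximate functional equations for their squares, which have length $q$.

Suppose that $q\asymp Q$ and that the mollifier has length $Q^{\theta/2}$. The mollified square is then a combination of eigenvalues $\lambda_f(j)$ with $j$ up to about $Q^{1+\theta}$, and Petersson's formula leads to sums of the shape
\[
 \sum_{q\asymp Q}\ \sum_{c\ge1}\ \sum_ja(j)\,\frac{S(1,j;cq)}{cq}\,J_{k-1}\Bigl(\frac{4\pi\sqrt j}{cq}\Bigr),
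\]
which must be shown to be smaller than $Q$. Essentially $c\le Q^{(\theta-1)/2}$. As in~\cite{BCL23}, we fix $c$ and apply Kuznetsov's formula of level $c$ to the sum over $q$. For a cusp form $\pi$ of level $c$, the sum $\sum_ja(j)\lambda_\pi(j)$ is once more a truncation of two $L$-functions divided by two others, now those of $\pi$. Under GRH it is $O(Q^\eps)$. The cusp forms therefore contribute $O(Q^{(\theta-1)/2+\eps})$, which is acceptable for $\theta<3$.

For an Eisenstein series the numerator may have poles. We keep separate track of the lengths of the numerator and of the denominator. The numerator has length only about $Q$, and the Eisenstein spectrum is so sparse that we can afford to bound the numerator trivially.

The resulting proportions are
\[
 1-\frac1{1+\theta}\quad\text{for even forms},\qquad 1-\frac1{(1+\theta)^3}\quad\text{for odd forms},
\]
and Theorem~\ref{thm:main} is the limit $\theta\to3$.

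\subsection{What is borrowed and what is new}
The formula for sums over newforms and its truncation are from~\cite{ILS00}. The passage to the complementary level is due to Baluyot, Chandee and Li~\cite{BCL23}, and was adapted to unweighted sums over squarefree levels in~\cite{CLM26}; both papers apply it to sums over primes. The main terms of the mollified moments have the form found for $\theta<1$ in~\cite{IS00,KM00,KMV00}. We compute them through averages of ratios, in the manner of Conrey and Snaith~\cite{CS07}. The ensembles in Proposition~\ref{prop:ceiling} are orthogonal analogues of the lattice ensembles of Tao~\cite{Tao19} and of Lagarias and Rodgers~\cite{LR20}.

The new analytic result is Theorem~\ref{thm:mean}, a mean value theorem with a power saving for truncated ratios of $L$-functions, of total length almost $Q^4$. The parity argument for Theorem~\ref{thm:joint} and the cancellation between the two signs in Proposition~\ref{prop:ceiling}(a) also appear to be new in this setting.

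\subsection{Organisation}
The trace formulas are stated in Section~\ref{sec:notation}. In Section~\ref{sec:ratios} we expand a truncated ratio in Hecke eigenvalues and bound it against an arbitrary form. The mean value theorem occupies Section~\ref{sec:mean}. Theorems~\ref{thm:main} and~\ref{thm:joint} are proved in Sections~\ref{sec:moments} and~\ref{sec:joint}, and Proposition~\ref{prop:ceiling} in Section~\ref{sec:remarks}.

\section{Notation and quoted results}\label{sec:notation}

\subsection{Averages over the family}
GRH is assumed in Sections~\ref{sec:notation}--\ref{sec:joint}. Implied constants may depend on $k$ and $\eps$, and $\eps>0$ may change from line to line. The letter $q$ always denotes a squarefree integer. For a nonzero $\Psi\in C_c^\infty(0,\infty)$ with $\Psi\geq 0$ put
\[
 \langle G\rangle=\sum_q\Psi\Bigl(\frac qQ\Bigr)\sum_{f\in H(q)}G(f)\Big/\sum_q\Psi\Bigl(\frac qQ\Bigr)\#H(q).
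\]
By~\cite[Corollary~2.14]{ILS00},
\begin{equation}\label{eq:dim}
 \#H^\pm(q)=\frac{k-1}{24}\varphi(q)+O(q^{5/6}).
\end{equation}
So the denominator of $\langle G\rangle$ is $\asymp Q^2$, and each sign has mass $\frac12+o(1)$. Letting $\Psi$ increase to the indicator function of $(0,1)$, we see that it is enough to prove our lower bounds for $\langle\,\cdot\,\rangle$.

\subsection{\texorpdfstring{$L$}{L}-functions}
We write $\pi$ for any one of the following objects.
\begin{itemize}[leftmargin=*]
\item A holomorphic or Maass newform with trivial character, of level $N_\pi$.
\item An Eisenstein series, with $L(s,\pi)=L(s-it,\chi)L(s+it,\bar\chi)$, where $t$ is real, $\chi$ is primitive, and $N_\pi$ is the square of the conductor of $\chi$.
\end{itemize}
Let $T_\pi$ be the weight in the holomorphic case, and $1+|t|$ otherwise, where $t$ is the spectral parameter. Write $L(s,\pi)=\sum\lambda_\pi(n)n^{-s}$, and let $\lambda_\pi(x)=0$ for non-integral $x$. The local parameters at $p$ have modulus at most $p^{7/64}$~\cite{KS03}.

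For cuspidal $\pi$ we have
\begin{equation}\label{eq:lindelof}
 L(s,\pi)^{\pm1}\ll\bigl(N_\pi T_\pi(1+|s|)\bigr)^\eps\qquad(\re s\ge\tfrac12+\eps).
\end{equation}
This follows from GRH by Littlewood's argument, in which the Borel--Carath\'eodory and three circles theorems are applied to $\log L$. The Ramanujan conjecture is not needed for it. For Eisenstein $\pi$, the bound for $L^{-1}$ holds in the same range, and the bound for $L$ holds for $\re s\ge1+\eps$.

\subsection{Sums over newforms}
For any level $N$, Petersson's formula evaluates the harmonic average of a product of two Fourier coefficients as
\begin{equation}\label{eq:petersson}
 \Delta_N(m,n)=\1_{m=n}+2\pi i^{-k}\sum_{c\ge1}\frac{S(m,n;cN)}{cN}J_{k-1}\Bigl(\frac{4\pi\sqrt{mn}}{cN}\Bigr).
\end{equation}
Put $\iota(n)=n\prod_{p\mid n}(1+1/p)$.

\begin{lemma}[{\cite[Proposition~2.11 and Lemma~2.12]{ILS00}}]\label{lem:ILS}
Let $v_1\mid q$ and $Y\ge1$. Let $a(j)$ be a finite sequence supported on $(j,q)=1$, such that $|\sum_ja(j)\lambda_f(j)|\le A$ for all newforms $f$ of weight $k$ and level dividing $q$. Then
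\begin{multline*}
 \sum_ja(j)\sum_{f\in H(q)}\lambda_f(v_1j)=\frac{k-1}{12}\sum_{\substack{bN=q\\b\le Y}}\frac{\mu(b)N}{\iota((v_1,b))}\sum_{\substack{m\le Y\\(m,N)=1}}\frac1m\sum_ja(j)\Delta_N(m^2,v_1j)\\+O\bigl(Aq^{1+\eps}Y^{-1/2+\eps}\bigr).
\end{multline*}
\end{lemma}

\subsection{Spectral expansions}
Every $\pi$ with $N_\pi\mid N$ generates a space of forms of level $N$. We use the orthonormal bases of these spaces constructed by Blomer and Mili\'cevi\'c~\cite[Section~5]{BM15}, and by Young~\cite[Section~8]{You19} for Eisenstein series. After division by the first coefficient of the normalised newform, the Fourier coefficients of a basis vector $\varpi$ belonging to $\pi$ take the form
\begin{equation}\label{eq:basis}
 \rho_\varpi(n)=\sum_{\ell\mid N/N_\pi}c_\varpi(\ell)\,\ell^{1/2}\lambda_\pi(n/\ell),\qquad c_\varpi(\ell)\ll N^\eps .
\end{equation}
In this notation
\begin{equation}\label{eq:petspec}
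 \Delta_N(m,n)=\sum_{N_0\mid N}\ \sum_{f\in H(N_0)}\omega_N(f)\sum_{\varpi}\overline{\rho_\varpi(m)}\rho_\varpi(n),\qquad \sum_{f\in H(N_0)}\omega_N(f)\ll\frac{N_0}N,
\end{equation}
where $\varpi$ runs over the $\tau(N/N_0)$ basis vectors belonging to $f$. The last estimate holds because $\Delta_{N_0}(1,1)\ll1$ and $\omega_N(f)=\omega_{N_0}(f)/[\Gamma_0(N_0):\Gamma_0(N)]$.

\begin{lemma}[Kuznetsov's formula]\label{lem:kuz}
For $\phi\in C_c^\infty(0,\infty)$ and $m,n,N\ge1$,
\[
 \sum_{N\mid c}\frac{S(m,n;c)}c\,\phi\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr)=\int\widehat\phi(\varpi)\,\overline{\rho_\varpi(m)}\rho_\varpi(n)\,d\varpi .
\]
Here $\varpi$ runs over the holomorphic, Maass and Eisenstein basis vectors of level $N$, and $\widehat\phi$ is the usual Bessel transform. The positive measure $d\varpi$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The cuspidal $\varpi$ with $T_\pi\le T$ have measure $O(N^\eps T^2)$.
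\item The Eisenstein $\varpi$ form $O(N^{1/2+\eps})$ copies of the line $t\in\mathbb R$, and on each of them $d\varpi\ll N^{-1+\eps}(1+|t|)^\eps dt$.
\end{enumerate}
\end{lemma}

This is~\cite[Lemma~3.1]{BCL23}, written in the bases~\eqref{eq:basis}. Property (i) is the spectral large sieve of Deshouillers and Iwaniec~\cite[Theorem~2]{DI82} for the first Fourier coefficient. Property (ii) follows from the normalisation in~\cite[Section~8]{You19} and the bound $L(1+2it,\chi^2)^{-1}\ll(N(1+|t|))^\eps$, since at most $N^{1/2}$ primitive characters have a conductor whose square divides $N$.

\begin{lemma}\label{lem:transform}
Fix $W_0\in C_c^\infty(0,\infty)$. For $\Xi>0$ and $\tau\in\mathbb R$ let $\phi(x)=J_{k-1}(x)W_0(x/\Xi)(x/\Xi)^{i\tau}$. Then, for small $\eps$ and some constant $C$,
\begin{align*}
 \int_{\mathrm{cusp}}|\widehat\phi(\varpi)|\,T_\pi^\eps\,d\varpi&\ll(1+|\tau|)^CN^\eps\min(\Xi^2,\Xi^{2/3}),\\
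 \int_{\mathrm{Eis}}|\widehat\phi(\varpi)|\,T_\pi^\eps\,d\varpi&\ll(1+|\tau|)^CN^{-1/2+\eps}\min(\Xi^2,1).
\end{align*}
\end{lemma}

\begin{proof}
We use~\cite[Lemma~3.2]{BCL23}, which goes back to Blomer, Harcos and Michel. Let $\psi$ be supported on $x\asymp\Xi$, with $\psi^{(j)}\ll_j\Xi^{-j}$, and let $a\in\{0,\pm1\}$. Then there is $F\ll1+\Xi$ such that, for every $A\ge0$, the transform of $e^{iax}\psi(x)$ is
\[
 \ll(1+|\log\Xi|)\,F^{-1+\eps}(F/T_\pi)^A
\]
away from the exceptional eigenvalues. At the exceptional eigenvalues it is $\ll1+\Xi^{-1/2}$.

For $\Xi\le1$ our $\phi$ is $\Xi^{k-1}$ times such a function, with $a=0$. For $\Xi\ge1$ it is $\Xi^{-1/2}$ times a sum of two such functions, with $a=\pm1$. The derivatives of $(x/\Xi)^{i\tau}$ cost a power of $1+|\tau|$. Take $A=0$ for $T_\pi\le F$ and $A=3$ for $T_\pi>F$, and apply (i) and (ii), recalling that $k\ge4$.
\end{proof}

\section{Truncated ratios}\label{sec:ratios}

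\subsection{The expansion in Hecke eigenvalues}
Fix $e_1,e_2\in\{0,1\}$ and $e_3,e_4\in\{0,-1\}$, and put
\[
 D_\pi(s_1,\dots,s_4)=\prod_{i=1}^4L(\tfrac12+s_i,\pi)^{e_i}.
\]
Fix $0<\eta<1$ and let
\[
 X_1=Q^{1+\eta/4},\qquad X_2=Q^{3-\eta}.
\]
Let $W$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with Mellin transform $\widetilde W$. Define
\[
 \cI[F]=\frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}F(w,z)\,\widetilde W(w)\widetilde W(z)X_1^wX_2^z\,dw\,dz .
\]
Thus $\cI$ replaces $n^{-w}m^{-z}$ by $W(n/X_1)W(m/X_2)$. For $u\in\mathbb C^4$ with $0\le\re u_i\le1$ put $V=1+\sum|u_i|$ and
\[
 (s_1,s_2,s_3,s_4)=(u_1+w,\ u_2+w,\ u_3+z,\ u_4+z).
\]
The \emph{truncated ratio} is the Dirichlet polynomial $D_f^\flat(u)=\cI[D_f(s_1,\dots,s_4)]$.

Let $\re w,\re z\ge\eps$. At a prime $p$ write $x_i=p^{-1/2-s_i}$ and $|x|=\max|x_i|\le2^{-1/2}$. We expand the two kinds of Euler factor as
\[
 \prod_i(1-\lambda x_i)^{-e_i}=\sum_{\nu\ge0}\gamma(p^\nu)\lambda^\nu,\qquad
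 \prod_i(1-\lambda x_i+x_i^2)^{-e_i}=\sum_{\nu\ge0}B_\nu(p)\,U_\nu(\lambda/2),
\]
where $U_\nu$ is the Chebyshev polynomial of the second kind. Extend $\gamma$ multiplicatively; then $\gamma(v)\ll v^{-1/2+\eps}$.

The part of the second product of degree $n$ in the $x_i$ is a polynomial in $\lambda$ of degree at most $n$ and of the same parity as $n$. On $[-2,2]$ it is $\ll(n+1)^7|x|^n$. The $U_\nu(\lambda/2)$ are orthonormal for the Sato--Tate measure, and therefore
\begin{equation}\label{eq:B}
 B_\nu(p)=B_\nu^0(p)+O\bigl((\nu+1)^7|x|^{\nu+2}\bigr),\qquad B_\nu^0(p)\ll(\nu+1)^7|x|^\nu ,
\end{equation}
where $B_\nu^0$ is homogeneous of degree $\nu$ in the $x_i$, and $B_0^0=1$. By absolute convergence the expansion remains true for $\lambda=\lambda_\pi(p)$ with $p\nmid N_\pi$, and then $U_\nu(\lambda/2)=\lambda_\pi(p^\nu)$.

For squarefree $q$ and $d$ define
\begin{align*}
 a_{v,q}(j)&=\1_{(j,q)=1}\ \cI\Bigl[\gamma(v)\prod_{p\nmid q}B_{\ord_pj}(p)\Bigr],\\
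 a^*_{v,d}(j)&=\cI\Bigl[\gamma(v)\prod_{p\mid d}\bigl(\1_{p\nmid j}-B_{\ord_pj}(p)\bigr)\prod_{p\nmid d}B_{\ord_pj}(p)\Bigr].
\end{align*}
Then, for $f\in H(q)$,
\begin{equation}\label{eq:expand}
 D_f^\flat(u)=\sum_{v\mid q^\infty}\lambda_f(v)\sum_ja_{v,q}(j)\lambda_f(j),\qquad a_{v,q}(j)=\sum_{d\mid q}a^*_{v,d}(j).
\end{equation}
The purpose of the second identity is that $a^*_{v,d}$ does not depend on $q$.

The Dirichlet series inside $\cI$ contain only terms $n^{-w}m^{-z}$ with $j\mid nm$. Hence both sequences vanish for $j>4X_1X_2$. Moving the two contours to real part $\eps$ and using~\eqref{eq:B}, we get
\begin{equation}\label{eq:asize}
 a_{v,q}(j)\ll Q^\eps(vj)^{-1/2+\eps},\qquad a^*_{v,d}(j)\ll Q^\eps d^{-1/2+\eps}.
\end{equation}
If $q\ll Q$ and $f$ has weight $k$ and level dividing $q$, then $\sum_ja_{v,q}(j)\lambda_f(j)$ is $\cI$ applied to $\gamma(v)D_f$, with the Euler factors at $p\mid q$ removed. So the same shift and~\eqref{eq:lindelof} give
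\begin{equation}\label{eq:own}
 \sum_ja_{v,q}(j)\lambda_f(j)\ll(QV)^\eps v^{-1/2+\eps}.
\end{equation}

\subsection{The bound against an arbitrary form}
We need a version of~\eqref{eq:own} for every vector in Kuznetsov's formula, oldforms included. It must not lose a power of the level. Write $v=v_1v_2^2$ with $v_1$ squarefree.

\begin{lemma}\label{lem:key}
Let $N_\pi\mid N$, $\ell\mid N$ and $\tau\in\mathbb R$. If $\pi$ is cuspidal, then
\[
 \ell^{1/2}\sum_ja^*_{v,d}(j)\,j^{-i\tau}\lambda_\pi(v_1j/\ell)\ll\bigl(QVNT_\pi vd(1+|\tau|)\bigr)^\eps\Bigl(\frac{(d,\ell v)}d\Bigr)^{1/4}.
\]
If $\pi$ is an Eisenstein series, the same holds with an extra factor $X_1^{1/2}$.
\end{lemma}

\begin{proof}
The left side is $\cI[\gamma(v)\prod_pG_p]$, where
\[
 G_p=p^{\frac12\ord_p\ell}\sum_{\nu\ge0}\widetilde B_\nu(p)\,p^{-i\nu\tau}\,\lambda_\pi\bigl(p^{\nu+\ord_pv_1-\ord_p\ell}\bigr).
\]
Here $\widetilde B_\nu=B_\nu$ for $p\nmid d$, and $\widetilde B_\nu=\1_{\nu=0}-B_\nu$ for $p\mid d$. Let $D_p$ be the Euler factor at $p$ of $D_\pi(s_1+i\tau,\dots,s_4+i\tau)$. For $\re w,\re z\ge\eps$, both $G_p$ and $D_p$ are holomorphic, and $|D_p|\asymp1$.

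Suppose first that $p\nmid Nvd$. Replacing every $s_i$ by $s_i+i\tau$ multiplies $B^0_\nu$ by $p^{-i\nu\tau}$. So~\eqref{eq:B} gives $G_p-D_p\ll|x|^2$, and hence $G_p/D_p=1+O(p^{-1-2\eps})$.

For the remaining primes, sum over the exponent $\kappa\geq0$ of $p$ in the argument of $\lambda_\pi$. This gives
\[
 G_p\ll(1+\ord_p\ell)^7p^{\frac12\ord_pv_1}\sum_{\kappa\ge0}(\kappa+1)^8p^{-\kappa(1/2-7/64)}\ll(1+\ord_p\ell)^7p^{\frac12\ord_pv_1}.
\]
If $p\mid d$ and $p\nmid\ell v$, then $\widetilde B_0\ll1/p$, and we have the better bound $G_p\ll p^{-1/4}$.

Therefore $\prod_pG_p$ is $D_\pi(s_1+i\tau,\dots,s_4+i\tau)$ times a holomorphic function of size
\[
 \ll(Nvd)^\eps\,v_1^{1/2}\bigl((d,\ell v)/d\bigr)^{1/4}.
\]
The factor $v_1^{1/2}$ is absorbed by $\gamma(v)$. In the cuspidal case move both contours to real part $\eps$ and apply~\eqref{eq:lindelof}. In the Eisenstein case take $\re w=\frac12+\eps$ and $\re z=\eps$. No pole is crossed, because $z$ occurs only in reciprocals of $L$-functions.
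\end{proof}

\section{The mean value of a long truncated ratio}\label{sec:mean}

\subsection{Statement}
For squarefree $q$ consider a random system of Hecke eigenvalues with independent $\lambda(p)$. For $p\nmid q$ the law of $\lambda(p)$ is the $p$-adic Plancherel measure on $[-2,2]$, and $\lambda(p^\nu)=U_\nu(\lambda(p)/2)$. For $p\mid q$ we take $\lambda(p)=\pm p^{-1/2}$ with equal probability, and $\lambda(p^\nu)=\lambda(p)^\nu$. The expectation $\E_q$ then satisfies
\[
 \E_q\lambda(n)=n^{-1/2}\ \text{ if $n$ is a square},\qquad \E_q\lambda(n)=0\ \text{ otherwise}.
\]
We write $D$ and $D^\flat$ for the ratio and the truncated ratio formed with these eigenvalues.

\begin{theorem}\label{thm:mean}
Assume GRH and fix $0<\eta<1$. There are $\delta_0>0$ and $C$ such that, for smooth complex-valued $\Psi$ supported in a fixed compact subset of $(0,\infty)$,
\[
 \sum_q\Psi\Bigl(\frac qQ\Bigr)\Bigl(\sum_{f\in H(q)}D_f^\flat(u)-\frac{k-1}{12}\varphi(q)\,\E_qD^\flat(u)\Bigr)\ll\|\Psi\|_{C^C}\,V\,Q^{2-\delta_0}.
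\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:mean}}
Let $Z=Q^\delta$, where $\delta>0$ is small in terms of $\eta$. We use $\lesssim$ for an estimate that suppresses $(QV)^\eps$ and a norm $\|\Psi\|_{C^C}$.

\emph{Step 1: the primes dividing the level.} For $v\mid q^\infty$ and $f\in H(q)$ we have $\lambda_f(v)=\lambda_f(v_1)/v_2$ and $|\lambda_f(v)|=v^{-1/2}$. By~\eqref{eq:own}, the terms with $v>Z^2$ in~\eqref{eq:expand} contribute
\[
 \lesssim\sum_{v\mid q^\infty,\ v>Z^2}v^{-1+\eps}\lesssim Z^{-1}
\]
for each form. We discard them. The number of remaining $v$ is $\lesssim1$ for each $q$.

\emph{Step 2: the diagonal.} Apply Lemma~\ref{lem:ILS} with $a=a_{v,q}$ and $Y=Z^2$. By~\eqref{eq:own}, the errors add up to $\lesssim Q^2/Z$. Now insert~\eqref{eq:petersson}. Since $(j,q)=1$ and $v_1\mid q$, the equation $m^2=v_1j$ forces $v_1=1$ and $j=m^2$. The diagonal at level $q$ is therefore
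\[
 \frac{k-1}{12}\sum_{\substack{bN=q\\b\le Z^2}}\mu(b)N\sum_{\substack{v_2\mid q^\infty\\v_2\le Z}}\ \sum_{m\le Z^2}\frac{a_{v_2^2,q}(m^2)}{v_2m}.
\]
By~\eqref{eq:asize}, completing the three sums costs $\lesssim q/Z$. The completed expression is $\frac{k-1}{12}\varphi(q)\E_qD^\flat(u)$.

\emph{Step 3: removing the level from the coefficients.} In the off-diagonal terms write $a_{v,q}=\sum_{d\mid q}a^*_{v,d}$. What remains to be bounded is
\begin{equation}\label{eq:off}
 \sum_q\Psi\Bigl(\frac qQ\Bigr)\sum_{\substack{v\mid q^\infty\\v\le Z^2}}\frac1{v_2}\sum_{d\mid q}\ \sum_{\substack{bN=q\\b\le Z^2}}\frac{\mu(b)N}{\iota((v_1,b))}\sum_{\substack{m\le Z^2\\(m,N)=1}}\frac{\cK(N)}m,
\end{equation}
where
\[
 \cK(N)=\cK_{v,d,m}(N)=\sum_ja^*_{v,d}(j)\bigl(\Delta_N(m^2,v_1j)-\1_{m^2=v_1j}\bigr).
\]
For every $N\ll Q$ coprime to $m$, whether squarefree or not, we claim that
\begin{equation}\label{eq:pointwise}
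 \cK(N)\lesssim(v/d)^{1/4}.
\end{equation}
The indicator term is covered by~\eqref{eq:asize}. For $\Delta_N$ use~\eqref{eq:petspec}. Since $(m,N)=1$, Deligne's bound gives $\rho_\varpi(m^2)\lesssim1$. By~\eqref{eq:basis} and Lemma~\ref{lem:key}, the contribution of $\Delta_N$ is
\[
 \lesssim\sum_{N_0\mid N}\frac{N_0}N\sum_{\ell\mid N/N_0}\Bigl(\frac{\ell v}d\Bigr)^{1/4}\lesssim\Bigl(\frac vd\Bigr)^{1/4},
\]
as claimed. So the terms of~\eqref{eq:off} with $d>Z^6$ contribute $\lesssim Q^2/Z$.

\emph{Step 4: making the level a smooth variable.} There are at most $Z^{12}$ remaining quadruples $(v,d,b,m)$. Fix one. The conditions on $N$ are that it is squarefree, that it is coprime to $bm$, and that it is divisible by every prime which divides $vd$ but not $b$.

Write $\mu^2(N)=\sum_{g^2\mid N}\mu(g)$. By~\eqref{eq:pointwise}, the terms with $g>Z^{14}$ contribute $\lesssim Q^2Z^{-13}$ for each quadruple. After discarding them, remove the coprimality condition by M\"obius inversion. We are left with $\lesssim Z^{O(1)}$ sums
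\[
 \cK_E=\sum_{E\mid N}\Psi_1\Bigl(\frac N{Q_1}\Bigr)\cK(N),\qquad \Psi_1(x)=x\Psi(x),\quad Q_1=\frac Qb,\quad E\le Z^{40},
\]
each with a coefficient $O(Q)$. It is enough to prove that
\begin{equation}\label{eq:goal}
 \cK_E\lesssim Z^{O(1)}Q^{1-\eta/16}.
\end{equation}

\emph{Step 5: the complementary level.} By~\eqref{eq:petersson},
\[
 \cK_E=2\pi i^{-k}\sum_{c\ge1}\sum_ja^*_{v,d}(j)\sum_{E\mid N}\Psi_1\Bigl(\frac N{Q_1}\Bigr)\frac{S(m^2,v_1j;cN)}{cN}J_{k-1}(x),\qquad x=\frac{4\pi m\sqrt{v_1j}}{cN}.
\]
Insert a smooth dyadic partition of unity $G(j/J)$, where $1\le J\ll X_1X_2$. Put
\[
 \Xi_1=\frac{4\pi m\sqrt{v_1J}}{Q_1}\ll Z^{O(1)}Q^{1-3\eta/8},\qquad \Xi=\frac{\Xi_1}c .
\]
Then $N/Q_1=(\Xi/x)\sqrt{j/J}$, so $x\asymp\Xi$ in every nonzero term. We may therefore insert a redundant factor $W_0(x/\Xi)$, with a fixed $W_0\in C_c^\infty(0,\infty)$.

Next apply Mellin inversion to $\Psi_1$ and $G$ on the imaginary axis, with variables $i\tau$ and $i\tau'$. For fixed $c$ and $J$ this leaves an integral, against a rapidly decaying function of $(\tau,\tau')$, of
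\[
 \sum_ja^*_{v,d}(j)\,j^{-i\tau''}\sum_{cE\mid c'}\frac{S(m^2,v_1j;c')}{c'}\,\phi\Bigl(\frac{4\pi m\sqrt{v_1j}}{c'}\Bigr),\qquad\tau''=\frac\tau2+\tau',
\]
where $\phi$ is the function of Lemma~\ref{lem:transform}. By Lemma~\ref{lem:kuz} at level $cE$, this equals
\begin{equation}\label{eq:dual}
 \int\widehat\phi(\varpi)\,\overline{\rho_\varpi(m^2)}\ \sum_ja^*_{v,d}(j)\,j^{-i\tau''}\rho_\varpi(v_1j)\ d\varpi .
\end{equation}

\emph{Step 6: the sum over the complementary level.} By~\eqref{eq:basis}, $\rho_\varpi(m^2)\ll(cE)^\eps m^{1+\eps}$. By~\eqref{eq:basis} and Lemma~\ref{lem:key}, the sum over $j$ in~\eqref{eq:dual} is $\lesssim(cT_\pi(1+|\tau''|))^\eps$ for cuspidal $\varpi$, and $X_1^{1/2}$ times this for Eisenstein $\varpi$. Apply Lemma~\ref{lem:transform}, integrate over $\tau$ and $\tau'$, and sum over $c$. The dyadic block $J$ contributes
\begin{align*}
 &\lesssim Z^{O(1)}\sum_{c\ge1}c^\eps\Bigl\{\min\Bigl(\frac{\Xi_1^2}{c^2},\frac{\Xi_1^{2/3}}{c^{2/3}}\Bigr)+\frac{X_1^{1/2}}{c^{1/2}}\min\Bigl(\frac{\Xi_1^2}{c^2},1\Bigr)\Bigr\}\\
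 &\lesssim Z^{O(1)}\Bigl\{1+\Xi_1+X_1^{1/2}(1+\Xi_1)^{1/2}\Bigr\}\lesssim Z^{O(1)}Q^{1-\eta/16}.
\end{align*}
There are $O(\log Q)$ blocks, so~\eqref{eq:goal} follows. The total error is $\lesssim Q^2/Z+Z^{O(1)}Q^{2-\eta/16}$. Choose $\delta$ small in terms of $\eta$, and then $\eps$ small in terms of $\delta$. \qed

\section{Mollified moments and the proof of Theorem~\ref{thm:main}}\label{sec:moments}

\subsection{The mollifier}
Fix $2<\theta<3$ and put
\[
 \eta=3-\theta,\qquad \kappa=1/\theta,\qquad y=Q^{\theta/2},\qquad \cL=\log y .
\]
Let $R$ be a real polynomial divisible by $x^{21}$, and let $\widehat R(z)=\int_0^\infty R(x)e^{-zx}dx$. Write $1/L(s,f)=\sum\mu_f(m)m^{-s}$. Our mollifier is the real number
\begin{equation}\label{eq:moll}
 \cM(f)=2\sum_{m\le y}\frac{\mu_f(m)}{\sqrt m}R'\Bigl(\frac{\log(y/m)}\cL\Bigr)=\frac1{2\pi i}\int_{(2\cL)}\frac{2z\widehat R(z)e^z}{L(\frac12+z/\cL,f)}\,dz .
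\end{equation}

\subsection{The moments}
\begin{proposition}\label{prop:moments}
Assume GRH. Uniformly for $|\alpha|=1$ and $|\beta|=2$, as $Q\to\infty$,
\begin{align*}
 \bigl\langle\xi_f(\alpha/\cL)\cM(f)\bigr\rangle&\to e^{\kappa\alpha}\bigl(R'(1)+\alpha R(1)\bigr),\\
 \bigl\langle\xi_f(\alpha/\cL)\xi_f(\beta/\cL)\cM(f)^2\bigr\rangle&\to I(\alpha,\beta)+I(-\alpha,-\beta),
\end{align*}
where
\[
 I(\alpha,\beta)=\frac{e^{\kappa(\alpha+\beta)}}{\alpha+\beta}\int_0^1\bigl(R''+(\alpha+\beta)R'+\alpha\beta R\bigr)^2dx .
\]
Moreover $\langle\cM(f)^2\rangle\ll\cL^3$.
\end{proposition}

\begin{proof}
We begin with the second moment. Write $\alpha'=\alpha/\cL$ and $\beta'=\beta/\cL$.

\emph{Step 1: passage to the model.} The root number has square $1$, so
\begin{equation}\label{eq:afe}
 \xi_f(\alpha')\xi_f(\beta')=\sum_\pm\frac1{2\pi i}\int_{(2)}\xi_f(s\pm\alpha')\xi_f(s\pm\beta')\frac{ds}s .
\end{equation}
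Expand the two $L$-functions in series over $n_1$ and $n_2$. The weight of a term decays faster than any power of $n_1n_2/q$, so inserting $W(n_1n_2/X_1)$ costs $O(Q^{-100})$. In $\cM(f)^2$ we may insert $W(m_1m_2/X_2)$ at no cost, because $y^2=X_2$.

All sums are now finite. Use~\eqref{eq:moll} twice, with variables $z_1$ and $z_2$, and move the contours to $\re s=3/\cL$ and $\re z_i=3$. This expresses our quantity as an integral of $D_f^\flat(u)$, with $e=(1,1,-1,-1)$ and
\[
 u=(s\pm\alpha',\ s\pm\beta',\ z_1/\cL,\ z_2/\cL).
\]
The gamma factors decay exponentially in $s$, and $z\widehat R(z)\ll|z|^{-21}$. The power of $q$ can be absorbed into $\Psi$, at the price of a power of $1+|s|$. Hence Theorem~\ref{thm:mean} lets us replace $\sum_{f\in H(q)}$ by $\frac{k-1}{12}\varphi(q)\E_q$, with a power saving. We then remove the two factors $W$ in the same way as we inserted them.

\emph{Step 2: the Euler product.} For $p\nmid q$ we have $\E_q\lambda(p)^2=1+1/p$, and the odd moments vanish. So the Euler factor of $D$ has expectation
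\[
 1+x_1x_2+x_3x_4+x_3^2+x_4^2-(x_1+x_2)(x_3+x_4)+O\bigl(|x|^4+|x|^2/p\bigr).
\]
It follows that
\begin{equation}\label{eq:euler}
 \E_qD(s_1,\dots,s_4)=\frac{\zeta(1+s_1+s_2)\zeta(1+s_3+s_4)\zeta(1+2s_3)\zeta(1+2s_4)}{\prod_{i=1}^2\zeta(1+s_i+s_3)\zeta(1+s_i+s_4)}\,A_q(s_1,\dots,s_4).
\end{equation}
Here $A_q$ is holomorphic for $\re s_i>-\frac18$, and it is $O(\varrho(q))$ there, where $\varrho(q)=\prod_{p\mid q}(1+Cp^{-3/4})$ has bounded mean value. At $s_1=\dots=s_4=0$ each Euler factor of $D$ equals $1$, and so does each Euler factor of the quotient of zeta functions. Hence $A_q(0,0,0,0)=1$.

\emph{Step 3: the integrals.} Keep $\re z_i=3$ and move the $s$-contour to $\re s=-\frac1{20}$. By the Riemann Hypothesis we meet no zeros of the denominator, and the new integral saves a power of $Q$. There are poles at $s=0$ and at $s=\mp(\alpha'+\beta')/2$. The residues at the second pole cancel between the two signs in~\eqref{eq:afe}, because~\eqref{eq:euler} is symmetric in $s_1,s_2$ and $1/s$ changes sign.

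In the residue at $s=0$, the range $\max|z_i|>\cL^{1/2}$ is negligible by the decay of $\widehat R$. In the remaining range use $\zeta(1+x)^{\pm1}=x^{\mp1}(1+O(|x|))$, together with $(\sqrt q/2\pi)^{\alpha'+\beta'}=e^{\kappa(\alpha+\beta)}+O(1/\cL)$. The term with the upper sign becomes
\[
 \frac{e^{\kappa(\alpha+\beta)}}{\alpha+\beta}\cdot\frac1{(2\pi i)^2}\int_{(3)}\int_{(3)}\frac{\widehat F(z_1)\widehat F(z_2)e^{z_1+z_2}}{z_1+z_2}\,dz_1dz_2+O\bigl(\varrho(q)\cL^{-1/2}\bigr).
\]
Here $\widehat F(z)=(z+\alpha)(z+\beta)\widehat R(z)$ is the Laplace transform of $F=R''+(\alpha+\beta)R'+\alpha\beta R$. Write $1/(z_1+z_2)=\int_0^\infty e^{-(z_1+z_2)t}dt$. The normalised double integral is then $\int_0^1F(1-t)^2dt$, and we obtain $I(\alpha,\beta)$. The lower sign gives $I(-\alpha,-\beta)$. Now average over $q$ and use~\eqref{eq:dim}.

\emph{Step 4: the other two moments.} Let $Y=Q^{1/2+\eta/8}$. For $f\in H^\pm(q)$,
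\[
 \xi_f(\alpha')=\frac1{2\pi i}\int_{(2)}\xi_f(s+\alpha')Y^s\frac{ds}s\pm\frac1{2\pi i}\int_{(2)}\xi_f(s-\alpha')Y^{-s}\frac{ds}s .
\]
Moving the last contour far to the right shows that the second term is $O(Q^{-100})$. The first term has effective length $Y\sqrt q\ll X_1Q^{-\eta/8}$, so Step~1 applies with $e=(1,0,-1,0)$. The zeta quotient in~\eqref{eq:euler} is now $\zeta(1+2s_3)/\zeta(1+s_1+s_3)$, and again $A_q=1$ at the origin. The only pole crossed is $s=0$. It gives
\[
 \frac{e^{\kappa\alpha}}{2\pi i}\int_{(3)}(z+\alpha)\widehat R(z)e^z\,dz=e^{\kappa\alpha}\bigl(R'(1)+\alpha R(1)\bigr).
\]

For $\cM(f)^2$ take $e=(0,0,-1,-1)$. The zeta quotient is then $\zeta(1+s_3+s_4)\zeta(1+2s_3)\zeta(1+2s_4)$, which is $O(\cL^3)$ for $\re z_i=3$.
\end{proof}

For $r\in\{0,1\}$ define the detector
\[
 \mathcal X_r(f)=\cL^{-r}\xi_f^{(r)}(0)\,\cM(f).
\]

\begin{corollary}\label{cor:moments}
Let $h=R''$ and $\mathcal A_r=\int_0^1h(x)(1+\kappa-x)^rdx$. Then
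\[
 \langle\mathcal X_r\rangle\to\mathcal A_r,\qquad\langle\mathcal X_r^2\rangle\to2\mathcal A_r^2+\frac{2\kappa^{2r+1}}{2r+1}\int_0^1h^2 .
\]
\end{corollary}

\begin{proof}
Both sides of the limits in Proposition~\ref{prop:moments} are entire in $\alpha$ and $\beta$. By Cauchy's formula we may compare their Taylor coefficients. The first moments are $R'(1)=\mathcal A_0$ and $R(1)+\kappa R'(1)=\mathcal A_1$.

For the second moments put $\sigma=\alpha+\beta$ and $t=\alpha\beta$. The integral in $I(\alpha,\beta)$ equals
\[
 \int_0^1(R''+tR)^2+\sigma\bigl(R'(1)^2+tR(1)^2\bigr)+\sigma^2\int_0^1R'^2 .
\]
Multiply this by $e^{\kappa\sigma}$, and let $c_j(t)$ be the coefficient of $\sigma^j$ in the product. Then
\[
 I(\alpha,\beta)+I(-\alpha,-\beta)=2c_1(t)+2c_3(t)\sigma^2+O(\sigma^4).
\]
The constant term is $2c_1(0)=2R'(1)^2+2\kappa\int h^2$. The coefficient of $\alpha\beta$ is $2(c_1'(0)+2c_3(0))$, where
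\[
 c_1'(0)=R(1)^2+2\kappa\int_0^1RR'',\qquad 2c_3(0)=\frac{\kappa^3}3\int_0^1h^2+\kappa^2R'(1)^2+2\kappa\int_0^1R'^2 .
\]
Since $\int_0^1(RR''+R'^2)=R(1)R'(1)$, these add up to $\mathcal A_1^2+\frac13\kappa^3\int h^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mathcal N_r$ be the set of forms with $|\xi_f^{(r)}(0)|\ge(\log q)^{r-2}$. By Section~\ref{sec:idea}, $\mathcal N_0$ and $\mathcal N_1$ are exactly the two sets counted in the theorem. Outside $\mathcal N_r$ we have $\mathcal X_r\ll\cL^{-2}|\cM|$. Since $\langle\cM^2\rangle\ll\cL^3$, these forms contribute $O(\cL^{-1/2})$ to $\langle\mathcal X_r\rangle$. By Cauchy--Schwarz and Corollary~\ref{cor:moments},
\begin{equation}\label{eq:cs}
 \liminf_{Q\to\infty}\langle\1_{\mathcal N_r}\rangle\ \ge\ \frac12\cdot\frac{\mathcal A_r^2}{\mathcal A_r^2+\frac{\kappa^{2r+1}}{2r+1}\int_0^1h^2}.
\end{equation}
Here $h$ may be any nonzero real polynomial divisible by $x^{19}$. Such polynomials are dense in $L^2[0,1]$, and the right side is continuous in $h\neq0$ for the $L^2$ norm. We may therefore let $h$ tend to $(1+\kappa-x)^r$. For this function
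\[
 \mathcal A_r=\int_0^1h^2=\frac{(1+\kappa)^{2r+1}-\kappa^{2r+1}}{2r+1},
\]
and the right side of~\eqref{eq:cs} equals
\[
 \frac12\Bigl(1-\Bigl(\frac\kappa{1+\kappa}\Bigr)^{2r+1}\Bigr)=\frac12\Bigl(1-\frac1{(1+\theta)^{2r+1}}\Bigr).
\]
Let $\theta\to3$, and divide by the mass $\frac12$ of each sign. This gives $3/4$ for $r=0$ and $63/64$ for $r=1$. \qed

\section{The two signs together}\label{sec:joint}

\subsection{The density theorem}
Write the nontrivial zeros of $L(s,f)$ as $\frac12+i\gamma_f$. Let $\Phi$ be an even Schwartz function whose Fourier transform has compact support in $(-4,4)$. Under GRH,
\begin{equation}\label{eq:density}
 \Bigl\langle\sum_{\gamma_f}\Phi\Bigl(\frac{\gamma_f\log Q}{2\pi}\Bigr)\Bigr\rangle\to\int_{\mathbb R}\Phi+\frac{\Phi(0)}2 .
\end{equation}
With harmonic weights and all levels this is~\cite[Theorem~1.1]{BCL23}. For our average it is the explicit formula combined with~\cite[Lemmas~4.1 and~4.2 and Proposition~4.3]{CLM26}. The smaller support $(-3,3)$ is needed in that paper only for the term containing the root number, which does not occur in~\eqref{eq:density}.

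\subsection{Proof of Theorem~\ref{thm:joint}}
Choose a real, even $g\in C_c^\infty(-2,2)$ with $\int g=1$ and $\int g^2<\frac14+\eps$, and let $\Phi$ be the square of its Fourier transform. Then $\Phi\ge0$, $\Phi(0)=1$ and $\int\Phi<\frac14+\eps$. All the $\gamma_f$ are real, so~\eqref{eq:density} gives $\limsup\langle\rk(f)\rangle\le\frac34$.

The rank is odd exactly when $f$ is odd. Hence, for every $f$,
\[
 \rk(f)\ \ge\ \1_{f\text{ odd}}+2\cdot\1_{\rk(f)\ge2}.
\]
By~\eqref{eq:dim} the first term has mean $\frac12+o(1)$. Therefore $\limsup\langle\1_{\rk(f)\ge2}\rangle\le\frac18$. \qed

\section{Remarks and open problems}\label{sec:remarks}

\subsection{The limit of the method}
We prove Proposition~\ref{prop:ceiling}. Let $\mathcal V$ be the Vandermonde determinant in the $\cos\phi_j$. By Weyl's integration formula, the $n$ angles of a Haar-random matrix of determinant $1$ have density proportional to $\mathcal V^2$. For determinant $-1$ there are $n-1$ angles, with density proportional to $\mathcal V^2\prod\sin^2\phi_j$.

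\begin{proof}[Proof of Proposition~\ref{prop:ceiling}\textup{(a)}]
Put $M=8n$. Define $\mathbb P^\pm$ by the same two densities, but with each angle restricted to the $M$ multiples of $2\pi/M$. Both densities have degree $2n-2$ in each angle, and the discrete average is exact for trigonometric polynomials of degree less than $M$. So $\mathbb P^+$ and $\mathbb P^-$ are mimics.

Under $\mathbb P^+$ the points $\cos\phi_j$ form a determinantal process. Its kernel is built from the orthonormal functions $1$ and $\sqrt2\cos l\phi$, $1\le l<n$. The node $\phi=0$ has mass $1/M$, so it is occupied with probability $(2n-1)/M=\frac14-\frac1{8n}$.

It remains to treat the mixture. A polynomial in the traces of weight less than $M$ is a combination of irreducible characters of $O(2n)$ indexed by partitions of size less than $M$. Each such character is either $\chi_\mu$ or $\chi_\mu\cdot\det$, for a partition $\mu$ with $\ell(\mu)\le n$ rows. In the second case the indexing partition has size $|\mu|+2(n-\ell(\mu))$. We must show that every nontrivial character in this range has mean zero. For $\det$ this is clear, so let $0<|\mu|<M$.

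Put $l_i=\mu_i+n-i$. On the component of determinant $1$, $\chi_\mu$ is a constant multiple of
\[
 \frac{\det(\cos l_i\phi_j)_{i,j\le n}}{\det(\cos(n-i)\phi_j)_{i,j\le n}},
\]
and the constant is $1$ if $\mu_n=0$. On the other component $\chi_\mu$ vanishes if $\mu_n>0$, and otherwise equals
\[
 \frac{\det(\sin l_i\phi_j)_{i,j<n}}{\det(\sin(n-i)\phi_j)_{i,j<n}} .
\]
By Andr\'eief's identity and discrete orthogonality, both means vanish unless the $l_i$ are congruent modulo $M$, up to sign and order, to $0,1,\dots,n-1$.

In that case each $l_i$ is either less than $n$ or greater than $M-n$. Two large entries would force $|\mu|>2(M-2n)>M$. Hence $l_1=M\pm a$ for some $0\le a<n$, and the other entries are the numbers $0,\dots,n-1$ with $a$ left out. The condition $|\mu|<M$ leaves only $l_1=M-a$ with $a\ge1$. Then $|\mu|=M-2a$ and $\ell(\mu)=n-a$. So $\chi_\mu\cdot\det$ is indexed by a partition of size $M$, and does not occur. Finally, on our nodes
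\[
 \cos(M-a)\phi=\cos a\phi,\qquad\sin(M-a)\phi=-\sin a\phi .
\]
The means of $\chi_\mu$ under $\mathbb P^+$ and $\mathbb P^-$ are therefore opposite, and they cancel.
\end{proof}

Under $\mathbb P^-$ the node $\phi=0$ is never occupied. In the mixture, $1$ is therefore a multiple eigenvalue with probability $\frac18+O(\frac1n)$, which matches Theorem~\ref{thm:joint}.

\begin{proof}[Proof of Proposition~\ref{prop:ceiling}\textup{(b)}]
In the variables $x_j=\cos\phi_j$, the Haar density is proportional to $\mathcal V^2$ with respect to the measure $\frac2\pi\sqrt{1-x^2}\,dx$ in each variable. The orthonormal polynomials for this measure are the $U_l$, and $U_l(1)=l+1$.

Replace the measure by its Gauss--Radau quadrature with $4n$ nodes, one of which is $x=1$. The weights are positive, the rule is exact up to degree $8n-2$, and the weight at $1$ is $1/\sum_{l<4n}U_l(1)^2$. Since $\mathcal V^2$ has degree $2n-4$ in each variable, the result is a mimic. It is determinantal, and the node $x=1$ is occupied with probability
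\[
 \frac{1^2+2^2+\dots+(n-1)^2}{1^2+2^2+\dots+(4n)^2}=\frac1{64}+O\Bigl(\frac1n\Bigr).\qedhere
\]
\end{proof}

\subsection{Open problems}
Our results depend on GRH and on the average over the level. The conjecture that $\rk(f)\le1$ for almost all forms remains open, even under GRH.

\emph{Longer mollifiers.} For $\theta>3$ the complementary level $c$ in Section~\ref{sec:mean} can exceed $Q$, and bounding each $c$ separately no longer suffices. Proposition~\ref{prop:ceiling} concerns matrices and not $L$-functions, but it indicates that passing $3/4$ requires information from beyond this range.

\emph{Odd forms.} The mimic in Proposition~\ref{prop:ceiling}(b) is not required to fit into a mixture with the correct statistics for $\sigma<4$. We do not know whether those statistics can be used to improve $63/64$.

\emph{Weight two.} For $k=2$ the Bessel function $J_{k-1}$ vanishes too slowly at the origin for the sum over $c$ in Step~6 to converge, so this case needs a further argument.

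\end{document}
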